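\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{notation}[proposition]{Notation}

\newcommand{\R}{\mathbf{R}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\T}{^{\mathsf T}}

\title{Dimension, Inequalities and Degrees:\\
a Polynomial Bound in the Br\"ocker--Scheiderer Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Br\"ocker and Scheiderer, a subset of $\R^n$ defined by any
number of strict polynomial inequalities can be defined by $n$ of them. We
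prove that this can be done with polynomials of low degree. If the degrees of
the given polynomials add up to $D$, then degree $D^{2+o(1)}$ suffices for each
fixed $n$, and degree $2^{O(n^6)}D^{5n}$ suffices for all $n$ and $D$. The
bounds do not depend on the coefficients, and there is a lower bound $D/n$. In
particular the interior of a polytope with $s$ facets is defined by $n$
inequalities of degree $s^{2+o(1)}$, whatever its shape. As in Lombardi's
treatment of Krull dimension, the dimension enters through an algebraic
identity. We obtain that identity generically, move it off any given finite set
by a map preserving signs, and transport it by isometries of quadratic forms.
No Positivstellensatz and no {\L}ojasiewicz inequality is used.
\end{abstract}

\noindent MSC: 14P10, 11E81, 14Q20, 13C15, 52B11.

\medskip\noindent Key words: Dimension, Stability index, Basic semialgebraic
sets, Pfister forms, Degree bounds.

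\section*{Introduction}

This article concerns the degrees needed to describe an open set with as few
inequalities as the dimension allows. Let $\R$ be a real closed field and
$n\ge1$. For a list $g=(g_1,\dots,g_s)$ in $\A=\R[x_1,\dots,x_n]$ put
\[
S(g)=\{x\in\R^n : g_1(x)>0,\dots,g_s(x)>0\},\qquad |g|=\sum_i\deg g_i .
\]
The theorem of Br\"ocker and Scheiderer \cite{Br,Sch} says that $S(g)=S(f)$ for
some list $f$ of length $n$, however large $s$ may be, and that $n$ cannot be
lowered. It says nothing about $|f|$.

\paragraph{Dimension as an algebraic identity}~

\noindent
Lombardi \cite{Lom} showed that a ring has Krull dimension at most $n$ exactly
when any $n+1$ of its elements satisfy an identity of a fixed shape. For a
polynomial ring he derived this identity from algebraic dependence. His aim was
to give an explicit content to theorems whose hypothesis is a bound on the
dimension. Coquand \cite{Coq} did so for Kronecker's theorem on the number of
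equations of a variety.

The Br\"ocker--Scheiderer theorem is the corresponding statement for
inequalities, and it too rests on an identity. Write $a_I=\prod_{i\in I}a_i$.
We call $(a_1,\dots,a_r)$ \emph{sign singular} when there are polynomials
$\sigma_I$, nonzero and nonnegative on $\R^n$, such that
\begin{equation}\label{eq.rel}
\sum_{\emptyset\ne I\subset\{1,\dots,r\}}a_I\,\sigma_I=\sigma_\emptyset .
\end{equation}
Such an identity removes one inequality, provided that the $\sigma_I$ have no
zero on $S(a)$. For $r>n$, a count of unknowns gives an identity of low degree.
The difficulty is that its $\sigma_I$ may vanish on $S(a)$.

\paragraph{New degree bounds}~

\noindent
The following theorems are proved in Sections \ref{sec.quad} and
\ref{sec.exp}. In both, $g$ is any finite list in $\A$, $D=\max(1,|g|)$, and
the implied constants are absolute.

\medskip\noindent{\bf Theorem \ref{th.quad}} (almost quadratic bound).
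{\it There is a list $f$ of length $n$ with $S(f)=S(g)$ and
$|f|\le D^2\,(\log_2 4D)^{2^{O(n)}}$.}

\medskip\noindent{\bf Theorem \ref{th.exp}} (singly exponential bound).
{\it There is a list $f$ of length $n$ with $S(f)=S(g)$ and
$|f|\le 2^{O(n^6)}D^{5n}$.}

\medskip
If $S(g)$ is the interior of a polytope with $D$ facets, the equation of each
facet must divide some $f_i$, so that $|f|\ge D$. For every fixed $n$, the best
exponent of $D$ therefore lies between $1$ and $2$.

To our knowledge, no bound was known that is polynomial in $D$ for every $n$, or
singly exponential in $n$. Earlier work and the origin of our tools are
described in the historical note at the end.

\paragraph{The method}~

\noindent
We first reduce the list to length $n$ \emph{generically}, that is, up to a
hypersurface. This costs only a power of $\log D$. Next we compose the whole
computation with a rational map, close to the identity, that preserves the
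signs of the $g_i$. This moves the exceptional hypersurface off any prescribed
finite set, and multiplies degrees by $O(D)$. Finally, identities
\eqref{eq.rel} for the same list can be added, so that $n+1$ well chosen ones
give an identity without zeros on $S(g)$.

Removing an inequality changes the list. If a new map were needed for each new
list, the degree would be squared at every step. The main point is to avoid
this. Along with the current list we keep an isometry between its Pfister form
and the one obtained from the displaced generic computation. The next identity
is then read off this isometry by linear algebra.

\section{Sign singular sequences and quadratic forms}\label{sec.rel}

Throughout, $\delta$ is an integer $\ge1$, the constants in $O(\cdot)$ are
absolute, and $\K$ is the fraction field of $\A$.

\begin{notation}\label{not.size}
The concatenation of two lists is written $(a,b)$, and $1^\nu$ is a list of
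$\nu$ ones. The \emph{Pfister form} $\pf a$ is the diagonal form with entries
$a_I$. We identify it with its matrix. Thus $\pf{a,b}=\pf a\otimes\pf b$.

The letter $\Sigma$ denotes a nonempty finite subset of $\R^n$, and
$\cO_\Sigma$ is the ring of fractions whose denominator vanishes nowhere on
$\Sigma$. A matrix over $\cO_\Sigma$ has \emph{size} $\delta$ if it can be
written $N/q$, where $q$ vanishes nowhere on $\Sigma$, and $q$ and the entries
of $N$ are polynomials of degree $\le\delta$.

We write ``$\pf a\simeq\pf b$ at $\Sigma$, with size $\delta$'' when $a$ and
$b$ are positive on $\Sigma$, $|a|,|b|\le\delta$, and $G\T\pf aG=\pf b$ for a
square matrix $G$ over $\cO_\Sigma$ of size $\delta$. We say ``over $\K$''
instead of ``at $\Sigma$'' when $q$ and the entries of $a,b$ are only required
to be nonzero.
\end{notation}

Sizes add under sums and products of matrices, whatever their dimensions. The
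inverse $G^{-1}=\pf b^{-1}G\T\pf a$ has size $3\delta$. One may permute the
entries of a list, multiply one by the square of a polynomial without zeros on
$\Sigma$, or append the same entries to both lists. The effect on sizes is
additive.

We use two classical facts on quadratic forms. They are proved, with degree
bounds, in the Annex. The second, Lemma \ref{lem.round}, has the following
consequence: apply the matrix $\mathrm{diag}(\mathrm{Id},G)$ to
$\pf a\perp b\pf a$.

\begin{itemize}
\item[(P)] \emph{Let $a$ have length $\mu$, let $t=\pf a(v)$ for a polynomial
vector $v$, and let $b\in\A$. If $a$, $b$, $t$ are positive on $\Sigma$ and
$|a|,\deg b,\deg v\le\delta$, then $\pf{a,b}\simeq\pf{a,bt}$ at $\Sigma$, with
size $2^{O(\mu+1)}\delta$.}
\end{itemize}

\begin{definition}
Let $a$ be a list of length $r\ge2$. A \emph{relation} for $a$ is an identity
\eqref{eq.rel} in which all $\sigma_I\in\A$ are nonnegative on $\R^n$. It is
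\emph{strict} at a point if all the $\sigma_I$ are positive there.

A \emph{weight list} at $\Sigma$ is a list $\theta$ of polynomials that are
nonnegative on $\R^n$ and positive on $\Sigma$. It \emph{carries} the relation
in degree $\delta$ if $\sigma_I=\pf\theta(w_I)$ for polynomial vectors $w_I$ of
degree $\le\delta$.
\end{definition}

A sum of relations for $a$ is a relation, and it is strict wherever one of its
terms is. A relation that is strict on $\Sigma$ is carried by the weight list
formed by its own $2^r$ polynomials $\sigma_I$, with constant vectors $w_I$.

\begin{lemma}[removing one inequality]\label{lem.remove}
Given a relation for $a=(a_1,\dots,a_r)$, put
\[
t_k=\sum_{J\subset\{1,\dots,k-1\}}a_J\,\sigma_{J\cup\{k\}},\qquad
e_k=a_kt_k,\qquad s_k=e_1+\dots+e_k,
\]
and $b=(s_1e_2,\ s_2e_3,\ \dots,\ s_{r-1}e_r)$.
\begin{enumerate}
\item We have $S(b)\subset S(a)$, and $S(b)$ contains every point of $S(a)$ at
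which the relation is strict.
\item Let $\Sigma\subset S(a)$. Suppose that the relation is strict on $\Sigma$
and is carried in degree $\delta$ by a weight list $\theta$ at $\Sigma$, with
$|\theta|+|a|\le\delta$. Let $\mu$ be the length of $(\theta,a)$. Then
$\pf{\theta,a}\simeq\pf{\theta,1,b}$ at $\Sigma$, with size $2^{O(\mu)}\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. At a point of $S(b)$, induction on $k$ shows that all the $e_k$ are nonzero
and have the same sign. Their sum $s_r=\sigma_\emptyset$ is nonnegative, so
they are positive. If $a_1,\dots,a_{k-1}$ are positive at this point, then
$t_k\ge0$, hence $a_k>0$. Conversely, at a point of $S(a)$ where the relation
is strict, all the $t_k$, $e_k$, $s_k$ are positive.

2. The polynomials $e_k$, $s_k$ have degree $\le3\delta$, and $t_k$ is the
value of $\pf{\theta,a_1,\dots,a_{k-1}}$ on the vector $(w_{J\cup\{k\}})_J$.
Using (P) for $k=r,r-1,\dots,1$, we get
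$\pf{\theta,a}\simeq\pf{\theta,e_1,\dots,e_r}$.

The vectors $(1,1)$ and $(e,-s)$ are orthogonal for the form
$\langle s,e\rangle$, with values $s+e$ and $se(s+e)$. Hence
$\pf{s,e}\simeq\pf{s+e,\,se}$. Applying this to $(s_k,e_{k+1})$ for
$k=1,\dots,r-1$ gives $\pf{\theta,e_1,\dots,e_r}\simeq\pf{\theta,s_r,b}$.
Finally $s_r=\pf\theta(w_\emptyset)$, so (P) replaces $s_r$ by $1$. We have
composed $2r$ isometries, each of size $2^{O(\mu)}\delta$.
\end{proof}

The next lemma goes in the opposite direction.

\begin{lemma}[reading off a relation]\label{lem.read}
Let $a$ have length $r\ge2$, let $\Sigma\subset S(a)$, and let $\theta$ be a
weight list at $\Sigma$ with $|\theta|+|a|\le\delta$. Put $\rho=\pf\theta$, and
let $\mu$ be the length of $(\theta,a)$. Suppose that a rectangular matrix $U$
over $\cO_\Sigma$, of size $\delta$, satisfies
\[
U\T\pf{\theta,a}\,U=\rho\perp\langle1\rangle .
\]
Then $a$ has a relation that is strict on $\Sigma$ and is carried by
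$(\theta,1)$ in degree $2^{O(\mu)}\delta$.

In particular this holds if $\pf{\theta,a}\simeq\pf{\theta,1,c}$ at $\Sigma$,
with size $\delta$, for some list $c$.
\end{lemma}

\begin{proof}
Let $m=\dim\rho$. Write $\pf{\theta,a}=\rho\perp\alpha$, where $\alpha$ is the
orthogonal sum of the forms $a_I\rho$ for $I\neq\emptyset$. Let $(X\ \ z)$ be
the first $m$ rows of $U$, with $X$ square and $z$ a column. Choose
$\lambda\in\R$, $0<\lambda<1$, that is not an eigenvalue of $X(p)$ for any
$p\in\Sigma$. By Cramer's rule, $y=(\lambda-X)^{-1}z$ is a vector over
$\cO_\Sigma$ of size $m\delta$. We have
$U\binom y1=\binom{\lambda y}{w}$ for a vector $w$ of size $(m+1)\delta$.
Comparing values gives
\[
\alpha(w)=(1-\lambda^2)\rho(y)+1 .
\]
The right side is positive on $\Sigma$, so $w(p)\ne0$ for $p\in\Sigma$.

Clear the denominators of $w$ and $y$, and apply Lemma \ref{lem.general} to
$\alpha$. We obtain a polynomial vector $w'=(w'_I)_{I\ne\emptyset}$ with no
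coordinate vanishing on $\Sigma$, and a polynomial $h$ without zeros on
$\Sigma$, such that $hy$ is polynomial and
\[
\sum_{I\ne\emptyset}a_I\,\rho(w'_I)=\rho\bigl(\sqrt{1-\lambda^2}\,hy\bigr)+h^2 .
\]
All degrees are $O(m\delta)$. The right side is a value of
$\pf{\theta,1}=\rho\perp\rho$, so this is the required relation. For the last
assertion, take for $U$ a suitable set of $m+1$ columns of the isometry.
\end{proof}

\section{Generic descriptions}\label{sec.generic}

\begin{definition}
A list $c$ is a \emph{generic description} of an open set $S$ if
$S(c)\subset S$ and $S\setminus S(c)$ lies in the zero set of a nonzero
polynomial.
\end{definition}

In that case $S(c)$ is dense in $S$, so the entries of $c$ are nonnegative on
$S$. Generic descriptions can be composed, and concatenating them describes the
intersection.

The next proposition plays the part that Lombardi's identity plays for
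equations.

\begin{proposition}\label{prop.tsen}
Let $a$ have length $r\ge n+1$, with $S(a)\ne\emptyset$ and $|a|\le\delta$.
Then $a$ is sign singular. More precisely, it has a relation that is strict at
some point of $S(a)$ and is carried by the list $(1)$ in degree
$2^{O(r)}\delta$.
\end{proposition}

\begin{proof}
Put $\pi=\pf a$ and $t=n\delta$. We look for a nonzero vector $z$ of
polynomials of degree $\le t$ over $\R[\sqrt{-1}]$ with $\pi(z)=0$. This is a
system of homogeneous quadratic equations in $2^r\binom{t+n}n$ unknowns. The
number of equations is at most
\[
\binom{2t+\delta+n}{n}\le\Bigl(2+\frac1n\Bigr)^n\binom{t+n}n
<2^{n+1}\binom{t+n}n .
\]
As $\R[\sqrt{-1}]$ is algebraically closed, there is a nonzero solution
$z=u+\sqrt{-1}\,v$. The real vectors $u$ and $v$ are orthogonal for $\pi$ and
have the same value $c$.

Choose $p$ in the open set $S(a)$ with $z(p)\ne0$. Since $\pi$ is positive
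definite at $p$, we have $c(p)>0$. Lemma \ref{lem.round} gives $G$ over
$\cO_{\{p\}}$ with $G\T\pi G=c\pi$. The matrix $U$ with columns $G^{-1}u$ and
$G^{-1}v$ satisfies $U\T\pi U=\langle1,1\rangle$ and has size
$2^{O(r)}\delta$. Apply Lemma \ref{lem.read} with $\theta$ empty.
\end{proof}

\begin{proposition}\label{prop.chain}
Let $a$ have length $r\ge n$, with $S(a)\ne\emptyset$ and $|a|\le\delta$. Then
$S(a)$ has a generic description $c$ of length $n$ such that
$\pf{1,a}\simeq\pf{1,1^{r-n},c}$ over $\K$, with size $2^{O(r^2)}\delta$.
\end{proposition}

\begin{proof}
If $r>n$, Proposition \ref{prop.tsen} and Lemma \ref{lem.remove} give a list
$b$ of length $r-1$ with $\pf{1,a}\simeq\pf{1,1,b}$, with size
$2^{O(r)}\delta$. The relation is strict outside the zero set of the nonzero
polynomial $\prod_I\sigma_I$, so $b$ is a generic description of $S(a)$. Repeat
$r-n$ times.
\end{proof}

This is too expensive for long lists, so we shorten them first. For the list
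$g$ of the main theorems we put
\[
D=\max(1,|g|),\qquad L=\log_2(4D)\ge2 .
\]

\begin{lemma}\label{lem.hash}
Suppose $S(g)\neq\emptyset$. There is a list $a$ of length at most $3nL$ with
$S(a)=S(g)$, whose entries are products of the $g_i$ of degree at most $2D$.
\end{lemma}

\begin{proof}
Let $w=\prod g_i$. The sign vector of $g$ is constant on each semialgebraically
connected component of the hypersurface $\{y\,w(x)=1\}\subset\R^{n+1}$. By the
bound of Milnor and Thom \cite[\S11.5]{BCR}, an algebraic subset of $\R^m$
defined in degree $e$ has at most $e(2e-1)^{m-1}$ components. So $g$ takes at
most $(2D+1)^{n+1}$ sign vectors on $\{w\ne0\}$.

Choose $k=\lfloor(n+1)\log_2(2D+1)\rfloor+1$ subsets $I$ of $\{1,\dots,s\}$
independently and uniformly at random. A sign vector having a negative entry
makes all $k$ products $g_I$ positive with probability $2^{-k}$. Hence, for
some choice, this happens for none of the sign vectors taken by $g$. Let $a$
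consist of these $k$ products and of $w^2$. Then $k+1\le(n+1)L+2\le3nL$.
\end{proof}

\begin{proposition}\label{prop.tree}
Suppose $S=S(g)\ne\emptyset$. There is a complete binary tree of height $h$,
with $2^h\le8L$, and a list $c_B$ of length $n$ at each vertex $B$, with the
following properties.
\begin{enumerate}
\item At a leaf, the entries of $c_B$ are products of the $g_i$ of degree
$\le2D$. The intersection of the sets $S(c_B)$ over all leaves is $S$.
\item If $B$ has children $B'$ and $B''$, then $c_B$ is a generic description
of $S(c_{B'},c_{B''})$, and $\pf{1,c_{B'},c_{B''}}\simeq\pf{1,1^n,c_B}$ over
$\K$.
\item All the $|c_B|$, and the sizes of these isometries, are at most
$DL^{O(n^2)}$.
\end{enumerate}
Every $c_B$ has nonzero entries that are nonnegative on $S$, and the list at
the root is a generic description of $S$.
\end{proposition}

\begin{proof}
Complete the list of Lemma \ref{lem.hash} with ones, and cut it into
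$2^h\le 8L$ blocks of length $n$. These are the leaves. At every other vertex
apply Proposition \ref{prop.chain} with $r=2n$. By induction, $S(c_B)$ contains
$S$ minus a hypersurface, so the proposition applies. Each level multiplies the
bound by $2^{O(n^2)}$, and $2^h\le L^4$.
\end{proof}

\section{Moving the exceptional points}\label{sec.move}

\begin{lemma}\label{lem.avoid}
Let $T\subset\R^n$, and let $\mathcal F$ be a set of polynomials. Suppose that
for each $\Sigma\subset T$ some member of $\mathcal F$ vanishes nowhere on
$\Sigma$. Then there are at most $n+1$ nonzero members of $\mathcal F$ without
a common zero in $T$.
\end{lemma}

\begin{proof}
If $T$ is nonempty, choose a point of $T$ on each irreducible component of its
Zariski closure, and a member $F$ that vanishes at none of these points. The
Zariski closure of $T\cap\{F=0\}$ has smaller dimension. Continue with this
set.
\end{proof}

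Let $g$ be any list of nonzero polynomials with $|g|\le\delta$. For
$\eta\in\R^n$ and $f\in\A$ nonzero, put
\[
w=\prod_ig_i,\qquad Q=\Bigl(1+\sum_jx_j^2\Bigr)^{\delta},\qquad
\varphi_\eta(x)=x+\frac{w(x)}{Q(x)}\,\eta,\qquad
f^\eta=Q^{2\deg f}\,(f\circ\varphi_\eta).
\]
Then $f^\eta$ is a polynomial of degree at most $5\delta\deg f$, and
$f^\eta(x)$ has the sign of $f(\varphi_\eta(x))$. The operation
$f\mapsto f^\eta$ is multiplicative. We apply it to lists entry by entry.

\begin{lemma}\label{lem.move}
There is an open box $\mathcal B\subset\R^n$ around $0$ with the following
properties.
\begin{enumerate}
\item For $\eta\in\mathcal B$ we have $g_i^\eta=g_iu_i$, where $u_i$ is a
polynomial positive on $\R^n$. In particular $\varphi_\eta^{-1}(S(g))=S(g)$.
\item If $H\in\A$ is nonzero and $\Sigma\subset S(g)$, there is
$\eta\in\mathcal B$ such that $H^\eta$ vanishes nowhere on $\Sigma$.
\item Suppose $\pf a\simeq\pf b$ over $\K$, with size $\delta'$ and denominator
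$q$. If $a^\eta$ and $b^\eta$ are positive on $\Sigma$, and $q^\eta$ has no zero
there, then $\pf{a^\eta}\simeq\pf{b^\eta}$ at $\Sigma$, with size
$O(\delta\delta')$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Write $g_i(x+\tau\eta)=g_i(x)+\sum_{j=1}^{\deg g_i}\tau^jh_{ij}(x,\eta)$,
with $h_{ij}$ homogeneous of degree $j$ in $\eta$. Then
\[
g_i\circ\varphi_\eta=g_i\cdot\Bigl(1+\sum_{j=1}^{\deg g_i}
\frac{(w^j/g_i)\,h_{ij}}{Q^j}\Bigr).
\]
Each numerator is a polynomial of degree at most $j\delta$ in $x$. A monomial
of degree at most $2j\delta$ is bounded in absolute value by $Q^j$ on $\R^n$.
So for small $\eta$ the bracket is at least $1/2$ on all of $\R^n$. Its product
with $Q^{2\deg g_i}$ is the polynomial $u_i$.

2. For $p\in S(g)$ the map $\eta\mapsto\varphi_\eta(p)$ is an affine bijection.
So $\eta$ only has to avoid finitely many hypersurfaces.

3. Let $G$ be the isometry, and let $\Lambda_a$ be the diagonal matrix with
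entries $Q^{\deg a_I}$. Take $\Lambda_a^{-1}(G\circ\varphi_\eta)\Lambda_b$.
\end{proof}

The diagonal forms $\langle1,u,c,cu\rangle$ and $\langle1,u,cu,cu^2\rangle$
differ by a permutation and a square. So if $c$ is a product of the $g_i$ and
$c^\eta=cu$, then at every $\Sigma\subset S(g)$ we have
\begin{equation}\label{eq.leaf}
\pf{u,c}\simeq\pf{u,c^\eta},\qquad\text{with size }O(\delta(1+\deg c)).
\end{equation}
We never write $u$ as a sum of squares. We keep it as a weight.

\section{An almost quadratic bound}\label{sec.quad}

\begin{theorem}[almost quadratic bound]\label{th.quad}
For every list $g$ in $\A$, with $D=\max(1,|g|)$, there is a list $f$ of length
$n$ such that $S(f)=S(g)$ and $|f|\le D^2(\log_24D)^{2^{O(n)}}$.
\end{theorem}

Before the proof, we show that weights can be prevented from accumulating.

\begin{definition}
Two lists $a,b$ of the same length are \emph{$(\nu,\delta)$-linked} at $\Sigma$
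if there is a weight list $\theta$ at $\Sigma$, of length at most $\nu$, such
that $\pf{\theta,a}\simeq\pf{\theta,b}$ at $\Sigma$, with size $\delta$.
\end{definition}

Links can be composed and concatenated, by joining their weight lists. The
parameters $\nu$ add, and so do the sizes. Put $\nu_0=n(2^{n+1}+1)$.

\begin{lemma}\label{lem.compress}
If two lists $a,b$ of length $n$ are $(\nu,\delta)$-linked at $\Sigma$, they
are $(\nu_0,2^{O(\nu_0)}\delta)$-linked at $\Sigma$.
\end{lemma}

\begin{proof}
Each $b_i$ is the value of $\pf{\theta,a}$ on a column of the isometry. Clear
the denominator of this column and apply Lemma \ref{lem.general}. This gives
\[
h_i^2\,b_i=\sum_{I\subset\{1,\dots,n\}}a_I\,\sigma_{iI},
\]
where $h_i$ has no zero on $\Sigma$, and each $\sigma_{iI}$ is a value of
$\pf\theta$ that is positive on $\Sigma$. The $\sigma_{iI}$ are nonnegative on
$\R^n$, and all degrees are $O(\delta)$. The inverse isometry gives similar
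expressions for the $a_i$ in terms of the $b_I$.

Let $\theta'$ be the weight list formed by the $2n\cdot2^n$ coefficients of all
these expressions. Then $h_i^2b_i$ is the value of $\pf{\theta',a}$ on a
constant vector. Applying (P) $n$ times gives
$\pf{\theta',a,1^n}\simeq\pf{\theta',a,b}$. By symmetry,
$\pf{\theta',a,b}\simeq\pf{\theta',1^n,b}$. The weight list $(\theta',1^n)$ has
length $\nu_0$, and the sizes are $2^{O(\nu_0)}\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.quad}]
If $S=S(g)$ is empty, take $f=(-1,\dots,-1)$. Otherwise take the tree of
Proposition \ref{prop.tree}, and the maps $\varphi_\eta$ attached to $g$ with
$\delta=D$. Let $H$ be the product of the entries of all the $c_B$ and of the
denominators of all the isometries in the tree.

Call a pair $(\Sigma,\eta)$ \emph{admissible} if $\Sigma\subset S$,
$\eta\in\mathcal B$, and $H^\eta$ vanishes nowhere on $\Sigma$. By Lemma
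\ref{lem.move}, every $\Sigma\subset S$ belongs to an admissible pair. For such
a pair, $\varphi_\eta(\Sigma)$ lies in $S\cap\{H\ne0\}$, so all the lists
$c_B^\eta$ are positive on $\Sigma$. By the same lemma there is a bound
$\delta_*=D^2L^{O(n^2)}$ such that, at every inner vertex,
\begin{equation}\label{eq.node}
(c_{B'}^\eta,c_{B''}^\eta)\ \text{ and }\ (1^n,c_B^\eta)\quad
\text{are $(1,\delta_*)$-linked at }\Sigma .
\end{equation}

We now construct, for a suitable $\Gamma=2^{2^{O(n)}}$ and each vertex $B$ at
height $i$ above the leaves, a list $f_B$ of length $n$ such that:
\begin{itemize}
\item[(i)] $S(f_B)$ contains $S$, and is contained in $S(c_{B_0})$ for each
leaf $B_0$ below or equal to $B$;
\item[(ii)] for every admissible pair $(\Sigma,\eta)$, the lists $f_B$ and
$c_B^\eta$ are $(\nu_0,\Gamma^i\delta_*)$-linked at $\Sigma$.
\end{itemize}
The list $f_B$ does not depend on $(\Sigma,\eta)$, although the links do.

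At a leaf take $f_B=c_B$. Then (ii) follows from \eqref{eq.leaf}, after
increasing the constant in $\delta_*$.

At an inner vertex start from $f=(f_{B'},f_{B''})$, of length $r=2n$. We
shorten this list while keeping the following property.
\begin{itemize}
\item[$(*)$] The list $f$ satisfies (i), and for every admissible pair the
lists $(1^{2n-r},f)$ and $(1^n,c_B^\eta)$ are $(\nu,\delta)$-linked at
$\Sigma$.
\end{itemize}
By (ii) for the children and by \eqref{eq.node}, it holds at the start with
$\nu=2\nu_0+1$ and $\delta=O(\Gamma^{i-1}\delta_*)$.

Suppose that $(*)$ holds with $r>n$. Given $\Sigma\subset S$, choose $\eta$
making an admissible pair. Let $\theta$ be the weight list of the link,
followed by $1^{2n-r}$. Then
\[
\pf{\theta,f}\simeq\pf{\theta,1,1^{r-n-1},c_B^\eta}\quad\text{at }\Sigma .
\]
By Lemma \ref{lem.read}, $f$ has a relation that is strict on $\Sigma$, with
polynomials $\sigma_I$ of degree $2^{O(\nu+n)}\delta$. Apply Lemma
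\ref{lem.avoid} to $T=S$ and to the products $\prod_I\sigma_I$ of these
relations. It shows that a sum of at most $n+1$ of them is strict on all of
$S$.

Apply Lemma \ref{lem.remove} to this sum, taking its own $2^r$ polynomials
$\sigma_I$ as weights. We get a list $b$ of length $r-1$ with
$S\subset S(b)\subset S(f)$. Moreover $f$ and $(1,b)$ are
$(2^r,2^{O(\nu+2^r)}\delta)$-linked at every $\Sigma\subset S$. Composing
links, we see that $b$ satisfies $(*)$, with $\nu$ replaced by $\nu+2^r$ and
$\delta$ by $2^{O(\nu+2^r)}\delta$.

During these $n$ steps $\nu$ stays below $2\nu_0+1+n4^n=2^{O(n)}$. They end
with a list $f_B$ of length $n$, and multiply $\delta$ by $2^{2^{O(n)}}$ in
all. Moving $1^n$ into the weight list, we have a link between $f_B$ and
$c_B^\eta$. Lemma \ref{lem.compress} brings the number of weights back to
$\nu_0$. This proves (ii), with $\Gamma$ depending only on $n$.

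At the root, (i) gives $S(f_B)=S$, and (ii) gives $|f_B|\le\Gamma^h\delta_*$.
Since $2^h\le L^4$, this is at most $D^2L^{2^{O(n)}}$.
\end{proof}

\section{A singly exponential bound}\label{sec.exp}

\begin{theorem}[singly exponential bound]\label{th.exp}
For every list $g$ in $\A$, with $D=\max(1,|g|)$, there is a list $f$ of length
$n$ such that $S(f)=S(g)$ and $|f|\le2^{O(n^6)}D^{5n}$.
\end{theorem}

The preceding proof uses exponentially many weights. For a short list, one
fixed and much smaller weight list is enough.

\begin{proposition}\label{prop.short}
Let $a$ have length $r\ge n$, with $S=S(a)\ne\emptyset$ and $|a|\le\delta$.
There is a list $f$ of length $n$ with $S(f)=S$ and
$|f|\le2^{O(nr^2)}\delta^2$.
\end{proposition}

\begin{proof}
Take $c$ and the isometry given by Proposition \ref{prop.chain}. Let $H$ be the
product of its denominator and of the entries of $c$. Use the maps
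$\varphi_\eta$ attached to $a$. By Lemmas \ref{lem.move} and \ref{lem.avoid},
there are at most $n+1$ vectors $\eta_j\in\mathcal B$ such that the sets
$S_j=S\cap\{H^{\eta_j}\ne0\}$ cover $S$.

Write $a_i^{\eta_j}=a_iu_{ij}$, and let $\theta$ consist of $1$ and all the
$u_{ij}$. Its entries are positive on $\R^n$. By \eqref{eq.leaf} and Lemma
\ref{lem.move}(3), the following holds with $f=a$, $r'=r$ and
$\delta'=2^{O(r^2)}\delta^2$.
\begin{itemize}
\item[$(**)$] The list $f$ has length $r'$ and $S(f)=S$. For every $j$ and
every $\Sigma\subset S_j$ we have
$\pf{\theta,f}\simeq\pf{\theta,1^{r'-n},c^{\eta_j}}$ at $\Sigma$, with size
$\delta'$.
\end{itemize}
Suppose that $(**)$ holds with $r'>n$, and let $\mu$ be the length of
$(\theta,f)$. Apply Lemmas \ref{lem.read} and \ref{lem.avoid} on each $S_j$. We
get at most $(n+1)^2$ relations for $f$, all carried by $(\theta,1)$ in degree
$2^{O(\mu)}\delta'$, whose sum is strict on $S$. The form
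$\pf{\theta,1^{\ell}}$ is the orthogonal sum of $2^{\ell-1}$ copies of
$\pf{\theta,1}$. So this sum of relations is carried in the same degree by
$(\theta,1^\ell)$, where $\ell=1+\lceil2\log_2(n+1)\rceil$.

Lemma \ref{lem.remove} now gives a list $b$ of length $r'-1$ with $S(b)=S$,
such that for $\Sigma\subset S_j$
\[
\pf{\theta,1^{\ell+1},b}\simeq\pf{\theta,1^\ell,f}
\simeq\pf{\theta,1^{\ell+1},1^{r'-1-n},c^{\eta_j}}\quad\text{at }\Sigma .
\]
Thus $(**)$ holds for $b$, with $\theta$ replaced by $(\theta,1^{\ell+1})$ and
$\delta'$ by $2^{O(\mu+\ell)}\delta'$. There are $r-n$ steps, and throughout
$\mu\le1+r(n+1)+r(\ell+1)+r=O(nr)$. The bound follows.
\end{proof}

\begin{lemma}\label{lem.union}
Let $f$ and $f'$ be lists of length $n$, nonnegative on a set $S$, such that
$S(f)$ and $S(f')$ are contained in $S$. Let $F$ be the list of the $n^2$ sums
$f_i+f'_j$. Then $S(F)=S(f)\cup S(f')$.
\end{lemma}

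\begin{proof}
At every point $\min F=\min f+\min f'$. If this is positive, so is one of the
two terms. Conversely, if one term is positive, the point lies in $S$, and the
other term is nonnegative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.exp}]
We may assume that $S=S(g)$ is nonempty. Let $c$ be the list at the root in
Proposition \ref{prop.tree}, and let $H\ne0$ vanish on $S\setminus S(c)$. Use
the maps $\varphi_\eta$ attached to $g$, with $\delta=D$. By Lemmas
\ref{lem.move} and \ref{lem.avoid}, there are at most $n+1$ vectors
$\eta_j\in\mathcal B$ such that the $H^{\eta_j}$ are nonzero and have no common
zero on $S$. Since $S(c^{\eta_j})=\varphi_{\eta_j}^{-1}(S(c))$, each
$c^{\eta_j}$ is a generic description of $S$, and the sets $S(c^{\eta_j})$
cover $S$. Moreover
\[
|c^{\eta_j}|\le D^2L^{O(n^2)}\le\delta_0:=2^{O(n^3)}D^{5/2},
\]
where we used $L^N\le N!\,(2/\ln2)^N\,2^{L/2}$.

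Let $f,f'$ be generic descriptions of $S$ of length $n$, with
$|f|,|f'|\le\delta$. By Lemma \ref{lem.union}, and Proposition \ref{prop.short}
with $r=n^2$, there is a list $f''$ of length $n$ with
$S(f'')=S(f)\cup S(f')$ and $|f''|\le\Gamma\delta^2$, where
$\Gamma=2^{O(n^5)}$. It is again a generic description of $S$.

Merge the lists $c^{\eta_j}$ in pairs in this way. After
$k=\lceil\log_2(n+1)\rceil$ rounds a single list $f$ remains, and $S(f)=S$. As
$2^k\le2n$, we have $|f|\le(\Gamma\delta_0)^{2n}=2^{O(n^6)}D^{5n}$.
\end{proof}

\section{Towards an optimal bound}

We do not know whether the exponent $2$ in Theorem \ref{th.quad} can be lowered
to $1$. Proposition \ref{prop.tree} shows that it can for generic descriptions.
The second factor $D$ comes only from the composition with $\varphi_\eta$. Nor
do we have a single bound $2^{n^{O(1)}}D^{O(1)}$ containing both theorems.

Our results concern open sets in affine space. The Br\"ocker--Scheiderer
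theorem also holds on singular real varieties, and it has a version for basic
closed sets, with $n(n+1)/2$ inequalities. The maps $\varphi_\eta$ are not
available in those settings, and we claim no bound there. Finally, we bound
degrees and not running time: Proposition \ref{prop.tsen} requires the solution
of a large system of quadratic equations.

\appendix
\setcounter{section}{1}
\setcounter{proposition}{0}
\section*{Annex: Pfister forms with degree bounds}

We give here the two classical facts used above, in the form in which we need
them. For a quadratic form $\alpha$, the associated bilinear form is written
$\alpha(v,v')$.

\begin{lemma}\label{lem.general}
Let $\alpha$ be a diagonal form of dimension at least $2$, whose entries are
polynomials of degree $\le\delta$, positive on $\Sigma$. Let $v$ be a
polynomial vector of degree $\le\delta$ with $v(p)\ne0$ for all $p\in\Sigma$.
There are a polynomial $h$ of degree $\le\delta$, positive on $\Sigma$, and a
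polynomial vector $v'$ of degree $\le2\delta$, no coordinate of which vanishes
at any point of $\Sigma$, such that $\alpha(v')=h^2\alpha(v)$.
\end{lemma}

\begin{proof}
For a nonzero constant vector $\xi$ put $h=\alpha(\xi)$ and
$v'=\alpha(\xi)v-2\alpha(v,\xi)\xi$. Then $\alpha(v')=h^2\alpha(v)$. Fix
$p\in\Sigma$ and an index $i$, and view $v'_i(p)$ as a quadratic form in $\xi$.
If $v_i(p)=0$, it is a product of two nonzero linear forms. If $v_i(p)\ne0$, it
is nonzero, because a definite form of rank at least $2$ is not a product of
real linear forms. Choose $\xi$ outside these finitely many quadrics.
\end{proof}

\begin{lemma}[Pfister]\label{lem.round}
Let $a$ be a list of length $\mu$, positive on $\Sigma$, with $|a|\le\delta$.
Let $v$ be a polynomial vector of degree $\le\delta$ such that $t=\pf a(v)$ is
positive on $\Sigma$. There is a matrix $G$ over $\cO_\Sigma$, of size
$2^{O(\mu+1)}\delta$, with $G\T\pf aG=t\pf a$.
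\end{lemma}

\begin{proof}
For $\mu=0$ take $G=v$. Let $\mu\ge1$, and write $\pf a=\psi\perp a_\mu\psi$
with $\psi=\pf{a_1,\dots,a_{\mu-1}}$. By Lemma \ref{lem.general}, at the price
of dividing $G$ by $h$ at the end, we may suppose that $v=(v_1,v_2)$ has degree
$\le2\delta$ and that $t_1=\psi(v_1)$ and $t_2=\psi(v_2)$ are positive on
$\Sigma$. Thus $t=t_1+a_\mu t_2$.

By induction there are matrices $G_i$ with $G_i\T\psi G_i=t_i\psi$, and hence
$G_i\psi^{-1}G_i\T=t_i\psi^{-1}$. Put
\[
X=t_2^{-1}\,G_2\,\psi^{-1}G_1\T\psi\,G_2,\qquad
G=\begin{pmatrix}G_1&a_\mu G_2\\ G_2&-X\end{pmatrix}.
\]
Then $G_2\T\psi X=G_1\T\psi G_2$ and $X\T\psi X=t_1\psi$. These two equalities
give $G\T\pf aG=t\pf a$. The size satisfies
$s(\mu,\delta)\le C\,s(\mu-1,2\delta)+C\delta$ for an absolute constant $C$,
whence the bound.
\end{proof}

\section*{Historical note}

Br\"ocker proved that the number of inequalities is bounded in terms of the
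dimension alone \cite{Br84}. The exact value is due to Scheiderer \cite{Sch}
and Br\"ocker \cite{Br}. Mah\'e \cite{Ma} gave a proof based on Pfister forms
and the theorem of Tsen and Lang; see also \cite[\S6.5]{BCR}. The idea of
removing one inequality at a time by means of an identity such as
\eqref{eq.rel}, as in our Lemma \ref{lem.remove}, belongs to that approach. The
count in Proposition \ref{prop.tsen} is the argument of Tsen and Lang
\cite{La}. The passage from a complex to a real solution, and Lemma
\ref{lem.round}, are Pfister's \cite{Pf65,Pf67}. Lemma \ref{lem.read} is an
explicit form of Witt cancellation. Products over subsets were used to separate
sign conditions by Grigoriev \cite{Gr}, and Lemma \ref{lem.hash} is a variant
of that device.

The question of degrees was taken up by Bur\'esi and Mah\'e \cite{BM}, whose
work is the closest to ours. For closed polyhedra, descriptions by few
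inequalities were constructed by Gr\"otschel and Henk \cite{GH}, by Bosse,
Gr\"otschel and Henk \cite{BGH}, and by Averkov and Br\"ocker \cite{AB}. Those
constructions concern nonstrict inequalities and are not covered by our
theorems.

What we believe to be new is the displacement of the generic computation in
Section \ref{sec.move}, its transport through weighted isometries in Sections
\ref{sec.quad} and \ref{sec.exp}, and the resulting bounds.

\end{document}
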